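\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\aA}{\mathcal{A}}
\newcommand{\eE}{\mathcal{E}}
\newcommand{\gG}{\mathcal{G}}
\newcommand{\kK}{\mathcal{K}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\pP}{\mathcal{P}}
\newcommand{\HMF}{\mathrm{HMF}^{\rm gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\dq}{/\!\!/}

\title[Size of semistable matrix factorizations]
{Exponential lower bounds for Gepner semistable matrix factorizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
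Let $W$ be a homogeneous polynomial in $n$ variables which defines a
smooth complex hypersurface. We prove that every non-zero graded matrix
factorization of $W$ which is semistable at the Gepner point has rank at
least $2^{n/76}$, whatever the degree of $W$. For semistable objects
this gives the exponential growth predicted by Buchweitz, Greuel and
Schreyer, though not their constant. The main step is an explicit
inequality, valid for all graded matrix factorizations, which bounds the
dimension of the Ext groups between two objects by the rank of one and
the mass of the other.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $W\in A=\C[x_1,\dots,x_n]$ be a form of degree $d$ with an isolated
singularity at the origin. The B-branes of the Landau-Ginzburg model of
$W$ form the triangulated category $\HMF(W)$ of graded matrix
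factorizations~\cite{Orl}
\begin{align}\label{MF}
P^0\longrightarrow P^1\longrightarrow P^0(d).
\end{align}
Toda~\cite{Tod} conjectured that $\HMF(W)$ has a Bridgeland stability
condition $\sigma_G=(Z_G,\pP_G)$ for which the grade shift raises all
phases by $2/d$. He proved this in several cases of small dimension, and
asked which factorizations are $\sigma_G$-semistable.

For the standard grading the existence problem is now solved. Following
work on quintic 3-folds~\cite{OAI} and on Fano hypersurfaces of degrees
$3,4,6$~\cite{Wu}, Aravena, Liu and Tevelev~\cite{ALT} proved existence
and uniqueness of $\sigma_G$ for all smooth hypersurfaces. Their
construction passes through tensor products of quiver categories, and
does not display the matrices of a semistable object. In this paper we
study the most basic invariant of these matrices, namely their size.

\subsection{The size of a matrix factorization}
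We call
\begin{align*}
r(P)=\rank P^0+\rank P^1
\end{align*}
the \textit{rank} of (\ref{MF}). In physics it is the dimension of the
Chan-Paton space of the brane~\cite{Wal}. A conjecture of Buchweitz,
Greuel and Schreyer~\cite{BGS} from 1987 predicts that every non-trivial
factorization satisfies
\begin{align}\label{BGS}
r(P)\ge 2^{\lceil n/2\rceil}.
\end{align}
This is classical for quadrics~\cite{Kno}. Erman~\cite{Erm} treated
generic polynomials of given degree and strength, and Brown and
Walker~\cite{BW} related the graded case to a conjecture on sheaf
cohomology. For Ulrich bundles, a lower bound linear in $n$ is proved
in~\cite{LRT}.

Lefschetz formulas yield exponential bounds when a supertrace at a root
of unity of small order does not vanish (cf.~\cite{Pol2}). The central
charge $Z_G$ is a supertrace as well, and $r(P)\ge|Z_G(P)|$. But this is
of no use in large degree, since the residue field is semistable with
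$|Z_G|=(2\sin(\pi/d))^n$.

The analogue of (\ref{BGS}) for finite free resolutions is the total
rank conjecture, proved over regular rings of characteristic not two by
Walker~\cite{Wk}. Its extension to finite free complexes fails in
characteristic zero~\cite{IW} and holds in characteristic
two~\cite{VdB}.

\subsection{Result}
From now on $n\ge3$ and $d\ge3$. The \textit{mass} $m(E)$ of
$E\in\HMF(W)$ is the sum of $|Z_G|$ over the Harder-Narasimhan factors
of $E$. Our main result is the following:

\begin{thm}\label{thm:main}
Every non-zero object $E\in\HMF(W)$ satisfies
\begin{align}\label{ineq:main}
r(E)^{76}\ \ge\ 2^n\cdot\frac{|Z_G(E)|}{m(E)}.
\end{align}
In particular $r(E)\ge 2^{n/76}$ if $E$ is $\sigma_G$-semistable.
\end{thm}

The bound is independent of $d$, and nothing is assumed about the
degrees of the matrix entries. The residue field is semistable of rank
$2^n$ (Lemma~\ref{lem:residue}), so the order of growth is correct.

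\begin{cor}\label{cor:main}
(i) For every $W$, the least rank of a non-zero $\sigma_G$-semistable
object lies between $2^{n/76}$ and $2^n$.

(ii) A non-free graded maximal Cohen-Macaulay $A/(W)$-module whose
matrix factorization is $\sigma_G$-semistable needs at least
$2^{n/76-1}$ generators. Its rank is at least $2^{n/76-1}/d$.
\end{cor}

We deduce Theorem~\ref{thm:main} from an estimate which involves no
semistability assumption.

\begin{thm}\label{thm:hom}
For all $E,P\in\HMF(W)$ we have
\begin{align*}
\sum_{j=0}^{d-1}\sum_{i\in\Z}\dim\Hom(P,E(j)[i])
\ \le\ \left(\frac{49}{8}\,d\right)^{n} r(P)\,m(E).
\end{align*}
\end{thm}

A bound $C_P\cdot m(E)$ for the left hand side, with some constant $C_P$
depending on $P$, is proved in~\cite{ALT}. It is a mass-Hom bound in the
sense of~\cite{HLR}. Theorem~\ref{thm:hom} shows that the constant is
controlled by the rank of $P$, uniformly in $W$. Taking $E$ to be the
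residue field, one sees that the factor $d^n$ cannot be improved.

Our strategy for Theorem~\ref{thm:main} follows Walker~\cite{Wk}: we
bound the cohomology of a tensor power of $E$ from below by a trace, and
from above by ranks. The lower bound is a graded version of the cyclic
Adams operations of~\cite{BMTW}, and is easy. For finite complexes the
upper bound is easy as well, since one tensor factor can be filtered by
its terms. A matrix factorization has no such filtration, and
Theorem~\ref{thm:hom} replaces it.

The proof of Theorem~\ref{thm:hom} has two parts. First we find one
factorization $P$, with entries of large degree, for which the estimate
holds. For the Fermat polynomial this comes from averaging over its
symmetries, and we carry it to $W$ along a pencil. Then we pass from
this $P$ to all others by means of the Gepner point of an auxiliary
Fermat polynomial of degree \textit{smaller than} $d$. The periodicity
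of $\HMF(W)$ strictly raises the phases of that stability condition, so
its Harder-Narasimhan filtrations can be used to truncate periodic
complexes.

\subsection{Remaining problems}
We do not prove the conjecture (\ref{BGS}), and fall short of it in two
respects.

{\bf (i) The constant:}
We obtain $n/76$ in the exponent instead of $n/2$. The number $76$ is
not optimized, but we do not expect our estimates to reach the
conjectured value.

{\bf (ii) Unstable objects:}
The inequality (\ref{ineq:main}) is empty when the central charges of
the Harder-Narasimhan factors cancel. These factors may have larger rank
than $E$, so the general case does not follow from the semistable one.
Cancellation of Euler characteristics also underlies the examples
of~\cite{IW}.

\subsection{Plan of the paper}
Section~\ref{sec:Gep} fixes notation and states what we use
from~\cite{ALT}. Section~\ref{sec:trace} contains the lower bound for
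tensor powers. The test factorization is constructed in
Section~\ref{sec:test}, and the mass of a periodic complex is studied in
Section~\ref{sec:mu}. The theorems are proved in
Section~\ref{sec:proof}.

\section{Gepner type stability conditions and mass}\label{sec:Gep}
This section collects background material. Here and in
Lemma~\ref{lem:Fermat} we also allow $d=2$.

\subsection{Definitions}
Let $t$ be a variable of cohomological degree $2$ and internal degree
$-d$. Let $f\in A$ be a form of degree $d$, possibly zero. A
\textit{factorization} of $f$ is a bigraded free $A[t^{\pm1}]$-module
$P=\bigoplus_iP^i$ of finite rank $r(P)$, with an endomorphism $\delta$
of cohomological degree $1$ and internal degree $0$ such that
$\delta^2=tf$. Thus $P^{i+2}=P^i(d)$, and this is the same as data
(\ref{MF}). Tensor products of factorizations are taken over
$A[t^{\pm1}]$; the forms add and the ranks multiply. The dual $P^\vee$
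is a factorization of $-f$. By a \textit{twist} of $P$ we mean an object
$P(j)[i]$.

A factorization $X$ of $0$ is called a \textit{periodic complex}. We set
\begin{align*}
h(X)=\dim_{\C}H^0(X)+\dim_{\C}H^1(X),
\end{align*}
where all internal degrees are counted. We use the same notation when
the terms of $X$ are not free. The left hand side of
Theorem~\ref{thm:hom} equals $h(E\otimes P^\vee)$. It is finite because
the singularity is isolated.

We also need factorizations whose terms are arbitrary graded modules.
They form the absolute derived category $D(W)$, in which short exact
sequences give distinguished triangles. The homotopy category $\HMF(W)$
is a full triangulated subcategory of $D(W)$, and contains up to
isomorphism every factorization with finitely generated terms. We refer
to~\cite{BFK,EP} for these facts, and for the push-forward and pull-back
functors.

Put $\zeta=e^{2\pi\sqrt{-1}/d}$. If $P^i=\bigoplus_kA(u_{i,k})$, the
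central charge of $P$ is
\begin{align*}
Z_G(P)=\sum_k\zeta^{u_{0,k}}-\sum_k\zeta^{u_{1,k}}.
\end{align*}
It is multiplicative under tensor products.

\subsection{The Gepner point}
We use the standard notation for stability conditions~\cite{Bri}. The
input from~\cite{ALT} is as follows.

\begin{thm}\emph{(\cite{ALT})}\label{thm:ALT}
(i) There is a stability condition $\sigma_G=(Z_G,\pP_G)$ on $\HMF(W)$
with $\pP_G(\phi)(1)=\pP_G(\phi+2/d)$ for all $\phi$. It is unique up to
an even shift.

(ii) Let $i\colon H\hookrightarrow\C^n$ be a hyperplane such that $W|_H$
has an isolated singularity. Then $Z_G\circ i_*$ and the subcategories
$\{E: i_*E\in\pP_G(\phi)\}$ form a stability condition on $\HMF(W|_H)$.
\end{thm}

Part (ii) is the step by which~\cite{ALT} passes from Fermat polynomials
to arbitrary ones. We only use it when $\dim H\ge3$.

The mass is invariant under twists and additive on direct sums. For a
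distinguished triangle $E_1\to E_2\to E_3$, we have
\begin{align}\label{triangle}
m(E_2)\le m(E_1)+m(E_3)
\end{align}
by~\cite[Proposition~3.3]{Ike}. We use this without further mention.

\begin{cor}\label{cor:push}
(i) Linear automorphisms preserving $W$ preserve mass.

(ii) Let $\iota\colon\C^n\hookrightarrow\C^{n+N}$ be linear, and let
$\widetilde W$ and $W=\iota^*\widetilde W$ have isolated singularities.
Then $\iota_*$ preserves semistability, changes phases by a constant,
and multiplies mass by $|1-\zeta|^N$.
\end{cor}
\begin{proof}
Part (i) follows from uniqueness. For (ii), note that the projectivized
image of $\iota$ is transverse to $(\widetilde W=0)$. By Bertini's
theorem a general flag of linear spaces containing it has smooth
sections, so we may assume $N=1$. Then
$Z_G\circ\iota_*=(1-\zeta^{-1})Z_G$, and both parts of
Theorem~\ref{thm:ALT} together give the claim.
\end{proof}

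\subsection{The residue field}
The residue field $\C$ of $A$ defines an object of $\HMF(W)$. It is
represented by a Koszul factorization of rank $2^n$ (cf.~\cite{Dyc}).

\begin{lem}\label{lem:residue}
The object $\C$ is semistable, and $m(\C)=|1-\zeta|^n$.
\end{lem}
\begin{proof}
Let $B\to\C$ be the first Harder-Narasimhan factor, of phase $\phi$.
This morphism is non-zero, so $\C$ is a direct summand of
$B\otimes_A\C$. By the Koszul resolution, $B\otimes_A\C$ is an iterated
extension of objects $B(-j)[j]$ with $j\ge0$. These have phase at least
$\phi$. Hence $\C$ is semistable, and its mass is $|Z_G(\C)|$.
\end{proof}

\section{A trace formula for tensor powers}\label{sec:trace}
The aim of this section is the following lower bound. Its proof combines
cyclic tensor powers~\cite{BMTW} with an elementary case of the
Lefschetz formula (cf.~\cite{PV,Pol2}).

\begin{prop}\label{prop:trace}
Let $E\in\HMF(W)$ and $c\ge2$. There is a factorization $Y$ of $-W$ with
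$r(Y)=r(E)^{c-1}$ such that
\begin{align*}
h(E\otimes Y)\ge\left(\frac{cd}{2\pi}\right)^n|Z_G(E)|.
\end{align*}
\end{prop}
\begin{proof}
Let $\delta(x)$ be the differential of $E$, and put
$\xi=e^{2\pi\sqrt{-1}/cd}$. The matrix $\delta(\xi^kx)$ defines a
factorization $E_k$ of $\xi^{kd}W$. Since $\sum_{k=0}^{c-1}\xi^{kd}=0$,
the product $Y=E_1\otimes\cdots\otimes E_{c-1}$ is a factorization of
$-W$. Let $X=E\otimes Y$.

We set $t=1$ and write $E=U\otimes A$, where $U$ is a $\Z/2$-graded
vector space. Let $\rho\in\mathrm{GL}(U)$ act on the generator of $A(u)$
by $\zeta^u$. Then $\delta(\zeta x)=\rho\,\delta(x)\rho^{-1}$ and
$\str\rho=Z_G(E)$. Define an operator on $U^{\otimes c}$, with Koszul
signs, by
\begin{align*}
g(v_0\otimes\cdots\otimes v_{c-1})
=\pm\,v_1\otimes\cdots\otimes v_{c-1}\otimes\rho v_0.
\end{align*}
It has finite order and $\str g=\str\rho$. As $\xi^c=\zeta$, we have
$\delta_X(\xi x)=g\,\delta_X(x)g^{-1}$. Therefore
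$\Gamma\colon v(x)\mapsto g^{-1}v(\xi x)$ is an automorphism of finite
order of the complex $X$.

Tensor $X$ with the Koszul complex of $x_1,\dots,x_n$, letting $\Gamma$
act on the $k$-th exterior power by $\xi^k$. The result is
quasi-isomorphic to $X\otimes_A\C$, and it has a finite filtration with
factors $X\otimes\bigwedge^k\C^n[k]$. Computing the supertrace of
$\Gamma$ on its cohomology in these two ways, we get
\begin{align*}
(1-\xi)^n\str(\Gamma|H^*(X))=\str(g^{-1})=\overline{Z_G(E)}.
\end{align*}
The eigenvalues of $\Gamma$ are roots of unity and
$|1-\xi|\le2\pi/cd$, so the inequality follows.
\end{proof}

\section{Construction of a test factorization}\label{sec:test}
Here we prove an estimate as in Theorem~\ref{thm:hom} for one well
chosen object $P$. We set
\begin{align*}
a=\lfloor d/2\rfloor,\quad z_d=2\sin(\pi a/d),\quad
F_d=x_1^d+\cdots+x_n^d.
\end{align*}
Note that $z_d\ge\sqrt3$, and $z_d=2$ for even $d$. Let $K_d$ be the
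factorization of $F_d$ given by the tensor product of the pairs
$(x_i^a,x_i^{d-a})$. Then $r(K_d)=2^n$ and $|Z_G(K_d)|=z_d^n$.

\subsection{The Fermat case}

\begin{lem}\label{lem:Fermat}
Every $B\in\HMF(F_d)$ satisfies
$h(B\otimes K_d^\vee)\le(d/z_d)^n\,m(B)$.
\end{lem}
\begin{proof}
Consider the factorization $(y^a,y^{d-a})\otimes(x^a,x^{d-a})^\vee$ of
$y^d-x^d$. It consists of $2\times2$ matrices with determinant
$\pm(y^d-x^d)$. So its cokernel is a graded maximal Cohen-Macaulay
module of rank one on each of the $d$ lines $y=\eta x$, $\eta^d=1$. The
image of this module in its localization at one line is a grade shift of
$\C[x,y]/(y-\eta x)$. Passing to the kernel and repeating, we obtain a
filtration with one such factor for each $\eta$.

Now take the external product of $n$ copies. We see that the
factorization $K_d(y)\otimes K_d(x)^\vee$ of $F_d(y)-F_d(x)$ is, in the
homotopy category, an iterated extension of twists of the Koszul
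factorizations of the $d^n$ graphs $y_i=\eta_ix_i$.

Tensor with $B(x)$ and forget the action of the $x_i$. This is an exact
functor to $D(F_d(y))$. It sends each graph to a twist of the pull-back
of $B$ by the corresponding symmetry (cf.~\cite{Dyc,BFK}). This has mass
$m(B)$ by Corollary~\ref{cor:push}. On the other hand, every complex of
graded vector spaces is homotopy equivalent to its cohomology. So the
functor sends $K_d(y)\otimes K_d(x)^\vee$ to a direct sum of
$h(B\otimes K_d^\vee)$ twists of $K_d$. Therefore
\begin{align*}
h(B\otimes K_d^\vee)\,z_d^n\le h(B\otimes K_d^\vee)\,m(K_d)\le d^n\,m(B).
\end{align*}
\end{proof}

\subsection{The general case}

\begin{prop}\label{prop:test}
For every $E\in\HMF(W)$ there is a factorization $L$ of $-W$ of positive
rank, whose non-zero entries have degree at least $a$, such that
\begin{align*}
h(E\otimes L)\le\left(\frac{d}{2z_d}\right)^n r(L)\,m(E).
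\end{align*}
\end{prop}
\begin{proof}
There are three steps.

\smallskip
\noindent{\bf Step 1.}
We join $W$ to $F_d$ by linear sections of one Fermat polynomial. Write
$W=\ell_1^d+\cdots+\ell_N^d$ with linear forms $\ell_k$. The map
$\ell\colon\C^n\to\C^N$ is injective, as the singularity of $W$ is
isolated. Let $\widetilde F$ and $\widetilde K$ be the analogues of
$F_d$ and $K_d$ in $N+n$ variables. Let $C$ be the smooth affine curve
$\alpha^d+\beta^d=1$. The function $s=\beta^d$ is a finite map
$C\to\mathbb{A}^1$ of degree $d^2$. We define
\begin{align*}
\iota\colon\C^n\times C\to\C^{N+n},\quad
(x,\alpha,\beta)\mapsto(\alpha\,\ell(x),\beta x).
\end{align*}
Then $\iota^*\widetilde F=W+s(F_d-W)$, and $\iota_p$ is a linear
embedding for every $p\in C$. Functions on $C$ are given degree zero.

Pull back $\widetilde K$ by $x\mapsto(\epsilon\,\ell(x),x)$, where
$\epsilon^d=-1$. This gives a factorization $R$ of $F_d-W$. Let $R_s$ be
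the factorization of $s(F_d-W)$ obtained by multiplying the map
$R^1\to R^0(d)$ by $s$. On $\C^n\times C$ we set
\begin{align*}
\eE=E\otimes R_s,\qquad\kK=\iota^*\widetilde K^\vee.
\end{align*}
These are factorizations of $\iota^*\widetilde F$ and
$-\iota^*\widetilde F$ respectively. For each $p\in C$,
\begin{align*}
L_p=R_{s(p)}\otimes\kK_p
\end{align*}
is a factorization of $-W$ of rank $2^{N+n}r(R)$, with entries of degree
at least $a$. We will take $L=L_p$ for a very general $p$.

\smallskip
\noindent{\bf Step 2.}
Put $\vartheta=|1-\zeta|^N$. We claim that, as $j\to\infty$,
\begin{align}\label{thick}
m\bigl(\iota_*(\eE/(s-1)^j)\bigr)\le jd^2\,\vartheta\,r(R)\,m(E)+O(1).
\end{align}
The object $\iota_*(\eE/s^j)$ is an iterated extension of $jd^2$ objects
$\iota_{p*}(E\otimes R_0)$ with $s(p)=0$. One of the two maps of $R_0$
vanishes, so $m(E\otimes R_0)\le r(R)m(E)$. By
Corollary~\ref{cor:push}, the bound (\ref{thick}) holds with $s$ in
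place of $s-1$.

To compare the two points we use sections of large twists on
$\mathbb{P}^1$, in the spirit of~\cite{AP}. The map $(\iota,s)$ is
finite. So $\eE$ is a coherent factorization of $\widetilde F$ on
$\C^{N+n}\times\mathbb{A}^1$, without torsion over $\C[s]$. Finitely
many homogeneous generators, together with their images under $\delta$,
generate a coherent extension $\overline\eE$ to
$\C^{N+n}\times\mathbb{P}^1$ which is graded and $\delta$-stable. The
global sections $G_k$ of $\overline\eE\otimes\oO_{\mathbb{P}^1}(k)$ form
a factorization of $\widetilde F$ with finitely generated terms. Fix
$k\gg0$. By Serre vanishing, for all $j$ and $s_0\in\C$ multiplication
by $(s-s_0)^j$ gives an exact sequence
\begin{align*}
0\to G_k\to G_{k+j}\to\iota_*(\eE/(s-s_0)^j)\to0.
\end{align*}
Hence the masses for $s_0=0$ and $s_0=1$ differ by at most $2m(G_k)$.
This proves (\ref{thick}).

\smallskip
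\noindent{\bf Step 3.}
Let $q\in C$ satisfy $s(q)=1$, and let
$i_q\colon\C^n\to\C^n\times C$ be the inclusion of the fiber. Since
$\alpha(q)=0$, the factorization $\kK_q$ is a direct sum of $2^N$ twists
of $K_d^\vee$. By Lemma~\ref{lem:Fermat},
\begin{align*}
h(i_{q*}B\otimes\kK)\le2^N(d/z_d)^n\,m(B),\quad B\in\HMF(F_d).
\end{align*}
We apply Lemma~\ref{lem:sort} below to the summand of $\eE/(s-1)^j$ at
each such $q$. By (\ref{thick}), it shows that $\eE/(s-1)^j$ is an
iterated extension of objects $i_{q*}B$ with
$\sum m(B)\le jd^2r(R)m(E)+O(1)$. Consequently
\begin{align}\label{thick2}
h\bigl((\eE\otimes\kK)/(s-1)^j\bigr)
\le jd^2\cdot2^N(d/z_d)^n\,r(R)\,m(E)+O(1).
\end{align}

In each internal degree, $\eE\otimes\kK$ is a complex of free
$\oO(C)$-modules of finite rank. Let $h_{\rm gen}$ be the sum, over all
internal degrees, of the generic ranks of $H^0$ and $H^1$. The left hand
side of (\ref{thick2}) is at least $jd^2h_{\rm gen}$. Letting
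$j\to\infty$, we obtain
\begin{align*}
h_{\rm gen}\le2^N(d/z_d)^n\,r(R)\,m(E).
\end{align*}
Finally $h(E\otimes L_p)=h_{\rm gen}$ for all $p$ outside a countable
set.
\end{proof}

It remains to establish the lemma invoked in Step~3. The sorting
argument in its proof comes from~\cite[\S1.3]{BBD}.

\begin{lem}\label{lem:sort}
Suppose that $s(q)=1$, and let $\gG\in D(\iota^*\widetilde F)$ be an
iterated extension of objects of $i_{q*}\HMF(F_d)$. Then $\gG$ is an
iterated extension of objects $i_{q*}B_1,\dots,i_{q*}B_l$ such that
\begin{align*}
\vartheta\,\bigl(m(B_1)+\cdots+m(B_l)\bigr)=m(\iota_*\gG).
\end{align*}
\end{lem}
\begin{proof}
Write $i=i_q$. By Corollary~\ref{cor:push}, we may rotate the stability
condition on $\HMF(F_d)$ so that $\iota_{q*}=\iota_*i_*$ preserves
phases. Fix $\phi\in\mathbb{R}$, and let $\aA\subset\HMF(F_d)$ be the
heart with phases in $[\phi,\phi+1)$.

The fiber is a divisor with trivial normal bundle, so there is a
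triangle $B'[1]\to\mathbf{L}i^*i_*B'\to B'$. For $B,B'\in\aA$ it gives
an exact sequence
\begin{align*}
\Hom(B'[k],B)\to\Hom(i_*B'[k],i_*B)\to\Hom(B'[k+1],B).
\end{align*}
Thus the middle term vanishes for $k>0$, and for $k=0$ its elements come
from morphisms in $\aA$.

Refine the filtration of $\gG$ so that each factor lies in some
$i_*\aA[k]$. Suppose that $i_*B[k]$ is immediately followed by
$i_*B'[k']$ with $k'>k$. The extension of these two factors is the cone
of a morphism $i_*B'[k'-1]\to i_*B[k]$. If $k'>k+1$, this morphism is
zero and we exchange the factors. If $k'=k+1$, it comes from some
$f\colon B'\to B$. We then replace the two factors by $i_*(\ker f)[k+1]$
and $i_*(\operatorname{coker}f)[k]$. After finitely many moves the
shifts $k$ are non-increasing. The factors with a given $k$ then give,
after applying $\iota_*$, a filtration of the corresponding cohomology
object of $\iota_*\gG$ in the heart $\pP_G([\phi,\phi+1))$.

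If $\iota_*\gG=0$, it follows that all the factors vanish. Otherwise let
$\phi$ be the largest phase of $\iota_*\gG$. The factors with $k>0$
vanish. Those with $k=0$ have central charges of phase in
$[\phi,\phi+1)$ whose sum has phase $\phi$, so they are all semistable
of phase $\phi$. They form an object $\gG'\to\gG$ such that
$\iota_*\gG'$ is the first Harder-Narasimhan factor of $\iota_*\gG$, and
the lemma holds for $\gG'$. We conclude by applying induction on the
number of Harder-Narasimhan factors to the cone of $\gG'\to\gG$.
\end{proof}

\section{The mass of a periodic complex}\label{sec:mu}
We now attach to a periodic complex a number which behaves better than
$h$ under tensor products. We set
\begin{align*}
b=\left\lfloor\frac{d-1}{2}\right\rfloor,\quad K=K_{2b},\quad
I=(x_1^b,\dots,x_n^b)\subset A.
\end{align*}
Periodic complexes still satisfy $X^{i+2}=X^i(d)$. But throughout this
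section, masses and phases refer to the Gepner point of $\HMF(F_{2b})$.

\subsection{Definition}
Tensoring over $A$ makes $\HMF(F_{2b})$ a module over the bounded
complexes of graded free $A$-modules of finite rank. The term $A(u)[-i]$
changes phases by $u/b-i$. In particular $\Theta=(d)[-2]$ raises phases
by
\begin{align*}
\Delta=d/b-2>0.
\end{align*}
For a periodic complex $X$, let $X^+=\bigoplus_{i\ge0}X^i$. It is a
subcomplex of $X$, and is free over $A[t]$. The quotient
$X_j=X^+/t^jX^+$ is the bounded complex $X^0\to\cdots\to X^{2j-1}$. We
define
\begin{align*}
\mu(X)=\lim_{j\to\infty}\frac{m(X_j\otimes_AK)}{2^nj}.
\end{align*}
The limit exists by the next lemma, which is a variant of Langton's
elementary modifications~\cite{Lan}.

A \textit{$t$-module} will mean an $A$-free factorization $M$ of
$F_{2b}$, possibly of infinite rank, with a closed morphism
$t\colon\Theta M\to M$. We write
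$M\dq t^j=\Cone(t^j\colon\Theta^jM\to M)$. The octahedral axiom gives
triangles
\begin{align}\label{oct}
\Theta(M\dq t^j)\to M\dq t^{j+1}\to M\dq t.
\end{align}

\begin{lem}\label{lem:lattice}
Let $M=X^+\otimes_AK$. There are a $t$-module $Q$ of finite rank and a
closed morphism $f\colon M\to Q$ commuting with $t$, such that the
$t$-module $T=\Cone(f)[-1]$ satisfies
\begin{align*}
m(X_j\otimes_AK)=j\cdot m(T\dq t)+O(1).
\end{align*}
In particular $m(T\dq t)=2^n\mu(X)$.
\end{lem}
\begin{proof}
Put $M_j=X_j\otimes_AK$, which is isomorphic to $M\dq t^j$ in
$D(F_{2b})$. Choose $\psi$ with $M_1\in\pP_G(<\psi)$. As $\Delta>0$,
there is $j_0\ge1$ with $\Theta^{j_0}M_1\in\pP_G(\ge\psi)$. Let
$M_{j_0}\to Q$ be the Harder-Narasimhan truncation with
$Q\in\pP_G(<\psi)$ and with fiber $S\in\pP_G(\ge\psi)$. For $j\ge j_0$,
the kernel of $M_j\to M_{j_0}$ is an iterated extension of objects
$\Theta^iM_1$ with $i\ge j_0$. So the fiber of $M_j\to Q$ also lies in
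$\pP_G(\ge\psi)$.

Since $\Hom(\Theta S,Q)=0$, there is a morphism $\Theta Q\to Q$ which is
compatible up to homotopy with $t$ on $M_{j_0}$. Replacing $Q$ by a
mapping cylinder, we may assume that $M_{j_0}\to Q$ is a split injection
of graded modules. We extend the homotopy to $\Theta Q$ and correct the
morphism by its boundary. This makes $Q$ a $t$-module, and
$f\colon M\to M_{j_0}\to Q$ commutes strictly with $t$. We obtain
triangles
\begin{align}\label{TMQ}
T\dq t^j\to M\dq t^j\to Q\dq t^j.
\end{align}
In particular $T\dq t^j$ belongs to $\HMF(F_{2b})$.

We claim that
\begin{align}\label{window}
T\dq t\in\pP_G([\psi,\psi+\Delta)).
\end{align}
By (\ref{TMQ}), the object $T\dq t$ is an iterated extension of $Q[-1]$,
$\Theta Q$ and $M_1$. This gives the upper bound for its phases.

For the lower bound, note that $\Theta=(d-2b)$ on factorizations of
$F_{2b}$. So $t$ lowers the internal degree, and $t^j=0$ on $Q$ for
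$j\gg0$. Then $Q\dq t^j=Q\oplus\Theta^jQ[1]$. By (\ref{TMQ}), the object
$T\dq t^j$ is an extension of the fiber of $M_j\to Q$ by $\Theta^jQ$.
Hence it lies in $\pP_G(\ge\psi)$ for all $j\gg0$. By (\ref{oct}), so
does $T\dq t$, and (\ref{window}) is proved.

By (\ref{oct}), the object $T\dq t^j$ has a filtration with successive
factors
\begin{align*}
\Theta^{j-1}(T\dq t),\ \dots,\ \Theta(T\dq t),\ T\dq t.
\end{align*}
Their phases lie in disjoint decreasing intervals by (\ref{window}).
Therefore $m(T\dq t^j)=j\cdot m(T\dq t)$. The lemma follows from
(\ref{TMQ}) and $m(Q\dq t^j)\le2m(Q)$.
\end{proof}

\subsection{Tensor products}

\begin{prop}\label{prop:tensor}
Any two periodic complexes $X$, $Y$ satisfy
\begin{align*}
\mu(X\otimes Y)\le r(Y)\,\mu(X).
\end{align*}
Equality holds if the non-zero entries of $Y$ have degree at least $b$.
\end{prop}
\begin{proof}
Let $V=X^+\otimes_{A[t]}Y^+$. It is a subcomplex of $(X\otimes Y)^+$,
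and the quotient is a free $A$-module of finite rank placed in degree
zero. So Lemma~\ref{lem:lattice} for $X\otimes Y$ gives
\begin{align}\label{V}
m\bigl((V/t^j)\otimes_AK\bigr)=2^nj\,\mu(X\otimes Y)+O(1).
\end{align}

Write $Y^+=(Y^0\oplus Y^1)[t]$ with differential $\delta_0+t\delta_1$,
where $\delta_0$ is the differential of the two-term complex $Y_1$. Then
$\delta_0$ and $\delta_1$ anticommute and have square zero. Take $M$,
$Q$, $T$ as in Lemma~\ref{lem:lattice} for $X$, and let $M'$, $Q'$, $T'$
be their tensor products with $Y^+$ over $A[t]$.

The cone $T'\dq t$ is obtained from $T'$ by adjoining an odd variable
$\varepsilon$, and its differential is
\begin{align*}
\delta_T+\delta_0+t\delta_1+t\partial_\varepsilon
=(1-\varepsilon\delta_1)(\delta_T+\delta_0+t\partial_\varepsilon)
(1+\varepsilon\delta_1).
\end{align*}
Hence $T'\dq t\cong(T\dq t)\otimes_AY_1$, which has mass at most
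$2^nr(Y)\mu(X)$. By (\ref{oct}), we have
$m(T'\dq t^j)\le2^nj\,r(Y)\mu(X)$. Since $Q'$ has finite rank, it
follows that
\begin{align*}
m(M'\dq t^j)\le2^nj\,r(Y)\,\mu(X)+2m(Q').
\end{align*}
The left hand side is (\ref{V}), and the inequality is proved.

Now assume that the entries of $Y$ have degree at least $b$. We claim
that every $B\in\HMF(F_{2b})$ satisfies
\begin{align}\label{long}
m(Y_j\otimes_AB)=j\,r(Y)\,m(B).
\end{align}
Give a summand $A(u)$ of $Y^i$ the weight $w=u/b-i$. The differential
does not decrease weights, so $Y_j$ is filtered by the subcomplexes of
weight $\ge w$. Represent the Harder-Narasimhan filtration of $B$ by
subfactorizations with free quotients $B_\phi\in\pP_G(\phi)$. The tensor
product of the two filtrations has graded pieces
\begin{align*}
\bigoplus_{w+\phi=\chi}\mathrm{gr}_wY_j\otimes_AB_\phi.
\end{align*}
Such a piece is an iterated extension of objects of $\pP_G(\chi)$. So we
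have found the Harder-Narasimhan filtration of $Y_j\otimes_AB$, and
(\ref{long}) follows.

Finally, $X^+\otimes_AY^+$ is free over $A[t,t']$, where $t$ and $t'$
act on the two factors. The complex $X_j\otimes_AY_j$ is its tensor
product with $\C[t,t']/(t^j,t'^j)$ over $\C[t,t']$. Filter
$\C[t,t']/(t^j,t'^j)$ by the powers of $t-t'$. There are at most $2j$
factors. They are cyclic modules $\C[t]/(t^{k})$, whose lengths $k$ add
up to $j^2$. Thus $X_j\otimes_AY_j$ is an iterated extension of twists
of the corresponding complexes $V/t^k$. By (\ref{long}) and (\ref{V}),
\begin{align*}
j\,r(Y)\,m(X_j\otimes_AK)\le2^nj^2\mu(X\otimes Y)+O(j).
\end{align*}
Dividing by $2^nj^2$ and letting $j\to\infty$ gives the reverse
inequality.
\end{proof}

\subsection{Comparison with cohomology}

\begin{lem}\label{lem:upper}
If $h(X)<\infty$, then $\mu(X)\le(\pi/b)^n\,h(X)$.
\end{lem}
\begin{proof}
The functor $\ast\otimes^{\mathbf L}_AK$ is exact on the bounded derived
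category of finitely generated graded $A$-modules. It sends $\C$ to a
direct sum of $2^n$ twists of the residue field. By
Lemma~\ref{lem:residue}, this sum has mass at most $2^n(\pi/b)^n$. The
cohomology modules at the two ends of $X_j$ are independent of $j$ up to
grade shift. The others have total dimension at most $j\,h(X)$. Hence
$m(X_j\otimes_AK)\le j\,h(X)\,2^n(\pi/b)^n+O(1)$.
\end{proof}

\begin{lem}\label{lem:lower}
Let $X=E\otimes Y$, where $E$ and $Y$ are factorizations of $W$ and $-W$
respectively. Then $h(X)\le(27b/4)^n\,\mu(X)$.
\end{lem}
\begin{proof}
In one variable, the differential of $(x^b,x^b)\otimes(x^b,x^b)^\vee$ is
$x^b$ times an exact constant differential. So $K\otimes K^\vee$ is a
direct sum of $2^n$ twists of the Koszul complex of $I$, made periodic.
We apply Lemma~\ref{lem:Fermat} in degree $2b$ to $X_j\otimes_AK$, and
obtain
\begin{align*}
2^n\dim H^*(X_j/IX_j)\le b^n\,m(X_j\otimes_AK).
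\end{align*}
The dimension on the left is at least $(j-1)h(X/IX)$. Therefore
\begin{align}\label{modI}
h(X/IX)\le b^n\mu(X).
\end{align}

Let $J$ be the Jacobian ideal of $W$. Each $\partial_iW$ acts
null-homotopically on $X$, with homotopy
$t^{-1}\partial_i\delta_E\otimes1$. So the inclusion of $X$ into its
tensor product with the Koszul complex of
$\partial_1W,\dots,\partial_nW$ splits up to homotopy. As this sequence
is regular, $H^*(X)\to H^*(X/JX)$ is injective.

The ideal $J$ contains all forms of degree greater than $n(d-2)$. Since
$2b\ge d-2$, it contains $I^{2n+1}$. Thus $H^*(X)$ injects into
$H^*(X/I^{2n+1}X)$. The module $A/I^{2n+1}$ has a filtration by
$\binom{3n}{n}$ grade shifts of $A/I$, hence
\begin{align*}
h(X)\le\binom{3n}{n}h(X/IX)\le\left(\frac{27}{4}\right)^nh(X/IX).
\end{align*}
We conclude by (\ref{modI}).
\end{proof}

\section{Proofs of the main results}\label{sec:proof}
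It remains to combine the preceding three sections.

\subsection{Proof of Theorem~\ref{thm:hom}}
Put $Y=P^\vee$, and choose $L$ for $E$ as in
Proposition~\ref{prop:test}. The four bracketed factorizations in
\begin{align*}
(E\otimes Y)\otimes(L\otimes L^\vee)\cong(E\otimes L)\otimes(Y\otimes L^\vee)
\end{align*}
are periodic complexes, and the entries of $L\otimes L^\vee$ have degree
at least $a\ge b$. We apply the equality in
Proposition~\ref{prop:tensor} to the left hand side, and the inequality
to the right hand side. This gives
\begin{align*}
r(L)^2\mu(E\otimes Y)\le r(Y)\,r(L)\,\mu(E\otimes L).
\end{align*}
By Lemma~\ref{lem:upper} and Proposition~\ref{prop:test}, it follows
that
\begin{align*}
\mu(E\otimes Y)\le\left(\frac{\pi}{b}\cdot\frac{d}{2z_d}\right)^n
r(Y)\,m(E).
\end{align*}
Now Lemma~\ref{lem:lower} and $z_d\ge\sqrt3$ yield
\begin{align*}
h(E\otimes Y)\le\left(\frac{27\pi}{8\sqrt3}\,d\right)^n r(Y)\,m(E).
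\end{align*}
The theorem follows since $27\pi/\sqrt3<49$. \qed

\subsection{Proof of Theorem~\ref{thm:main}}
Take $Y$ as in Proposition~\ref{prop:trace}, and apply
Theorem~\ref{thm:hom} to $P=Y^\vee$. We obtain
\begin{align*}
\left(\frac{cd}{2\pi}\right)^n|Z_G(E)|\le h(E\otimes Y)
\le\left(\frac{49}{8}\,d\right)^n r(E)^{c-1}m(E).
\end{align*}
The powers of $d$ cancel, so for every $c\ge2$ we have
\begin{align*}
r(E)^{c-1}\ge\left(\frac{4c}{49\pi}\right)^n\frac{|Z_G(E)|}{m(E)}.
\end{align*}
For $c=77$, we have $4c/(49\pi)=44/(7\pi)>2$, which proves
(\ref{ineq:main}). If $E$ is semistable, then $m(E)=|Z_G(E)|$. \qed

\subsection{Proof of Corollary~\ref{cor:main}}
Part (i) follows from Theorem~\ref{thm:main} and
Lemma~\ref{lem:residue}. For (ii), suppose that the module is minimally
generated by $\nu$ elements. Its minimal $A$-free resolution gives a
factorization of rank $2\nu$, which is non-zero in $\HMF(W)$ as the
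module is not free. So $\nu\ge2^{n/76-1}$. Finally, $\nu$ is at most the
multiplicity of the module, which is $d$ times its rank. \qed

\end{document}
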